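\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem,algorithm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\Q}{\mathcal{Q}}
\renewcommand{\S}{\mathcal{S}}

\title{Below Factor 2 for Survivable Network Design\\ with Arbitrary Requirements and Bounded Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In the Survivable Network Design Problem (SNDP) each pair of nodes asks for some number of edge-disjoint paths, and we seek a cheapest subgraph that provides them. Jain's $2$-approximation [Combinatorica'01] has not been improved in general. The factor $2$ has been beaten for tree, forest and connectivity augmentation, for Steiner forest, and for the $2$-edge-connected spanning subgraph problem with bounded costs. Each of these results is tied to a particular pattern of requirements.

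We beat it for \emph{arbitrary} requirements when the costs live on one scale. For every fixed $M$ we give a $(2-\Omega(M^{-3}))$-approximation for SNDP with edge costs in $[1,M]$ and no Steiner nodes. For unit costs the ratio is $1.96$ whenever the network has to be connected. If Steiner nodes are present but no terminal has requirement exactly $1$, we beat $2$ against the cut LP as long as the LP value per terminal is within a constant factor of the smallest edge cost.

The main tool is a rounding step that works for every requirement function. It raises some nearly half-integral variables and lowers the others, starting from a random choice and flipping violated cuts. The flips never leave one coset of the cut space, and this forces linearly many variables to stay lowered. SNDP with unrestricted costs remains open.
\end{abstract}

\section{Introduction}

An instance of the Survivable Network Design Problem (SNDP) consists of an undirected multigraph $G=(V,E)$ with $n$ nodes, edge costs $c_e\ge 0$, and an integer requirement $r(u,v)\ge 0$ for each pair of nodes. The task is to find a cheapest set $F\subseteq E$ that contains $r(u,v)$ edge-disjoint $u$-$v$ paths for all $u,v$. Each edge can be bought at most once. We write $r(v):=\max_u r(u,v)$, and call $v$ a \emph{terminal} if $r(v)\ge1$ and a \emph{Steiner node} otherwise.

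Jain \cite{J01} gave a $2$-approximation for SNDP. In their paper on the Forest Augmentation Problem (FAP), Grandoni, Jabal Ameli and Traub \cite{GJT22} ask whether this factor can be improved at all. Progress on this question has come from restricting the requirements: they are the same for all pairs, or at most one, or exceed the present connectivity by one. The algorithms depend on the resulting structure, such as ears, arborescences, or a tree or cactus of minimum cuts. None of this structure is available when the requirements vary freely from pair to pair.

We leave the requirements arbitrary and restrict the costs instead. Our main result is the following.

\begin{theorem}\label{thr:main}
For every fixed integer $M\ge1$ there is a $\big(2-\frac{1}{3\cdot10^9M^3}\big)$-approximation algorithm for SNDP without Steiner nodes and with edge costs in $[1,M]$.
\end{theorem}

Here and below the algorithms are randomized. Their guarantees always hold, and their expected running time is polynomial in the input size. In Theorem~\ref{thr:main} the exponent is $O(M)$. The requirements may be arbitrarily large. To our knowledge the theorem is new even for $M=1$. It cannot hold relative to the cut LP, whose integrality gap tends to $2$ for spanning trees of a unit-cost cycle.

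We have not optimized the constant. A much better one is available in the most common unweighted setting.

\begin{theorem}\label{thr:unit}
There is a $1.96$-approximation algorithm for unit-cost SNDP without Steiner nodes on instances whose optimum is at least $n-1$.
\end{theorem}

The condition holds if every feasible network is connected, as in the classical model with node types $r_v\ge1$ and $r(u,v)=\min\{r_u,r_v\}$. It also holds if $r(v)\ge2$ for all $v$.

Our last result allows any number of Steiner nodes and any positive costs. Let $\lp$ be the value of the cut LP and $c_{\min}$ the smallest edge cost.

\begin{theorem}\label{thr:steiner}
Given an SNDP instance with positive costs and $t\ge 2$ terminals, none of which has $r(v)=1$, one can compute a solution of cost at most
\[
\Big(2-\frac{1}{1800}\Big(\frac{c_{\min}\cdot t}{\lp}\Big)^{2}\Big)\cdot\lp .
\]
\end{theorem}

These results fall short of a better-than-$2$ approximation for SNDP in general. They do not allow edges of cost zero, so they do not subsume FAP. Some restriction on Steiner nodes is also to be expected: by scaling, rounding and subdividing edges, unit-cost SNDP with arbitrarily many Steiner nodes is essentially the general problem. Section~\ref{sec:overview} explains the ideas behind the proofs.

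\subsection{Previous and Related Work}

The closest earlier result is due to Hommelsheim and Kollenberg \cite{HK26}. They give a $(2-\frac1{5M+3})$-approximation for the $2$-Edge-Connected Spanning Subgraph problem ($2$-ECSS) with costs in $[1,M]$. This is the case $r\equiv2$ of Theorem~\ref{thr:main}, and for it their ratio is better than ours. We follow their first step: either many LP values exceed $\frac12$, which improves Jain's bound, or a basic solution is nearly half-integral. They then repair the three-edge cuts and apply a rounding theorem for half-integral $2$-ECSS solutions. Both of these steps are specific to $r\equiv2$. We replace them, and we also treat nodes of requirement $1$ and Steiner nodes, for which the first step fails.

Counting the fractional variables of a basic solution was used by Gabow, Goemans, Tardos and Williamson \cite{GGTW09} for unweighted $k$-ECSS. On its own it beats $2$ for unit costs only if the LP value is at least $(1+\Omega(1))n$. For unweighted $2$-ECSS the barrier was broken by Khuller and Vishkin \cite{KV94}, and ratios below $\frac54$ are now known \cite{HLL26}. Krysta \cite{K03} treated unit costs with node types in $\{1,2\}$.

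Among augmentation problems, ratios below $2$ are known for FAP \cite{GJT22,H25} and for weighted tree augmentation \cite{TZ21,CDKS26}, recently also relative to the cut LP \cite{ABM26}. Fu, Klein and Koh \cite{FKK26} beat $2$ for weighted $2$-ECSS when all LP values are at most $\frac34-\varepsilon$.

For Steiner forest the barrier was broken by Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi \cite{AGHJM25}, and their proof was simplified by Gupta and Traub \cite{GT25}. Section~\ref{sec:many} adapts their idea of buying \emph{autarkic} sets of terminals. We measure such sets against an optimal dual solution of the SNDP relaxation rather than a moat-growing dual.

Our rounding step combines two classical facts. One is the local search for maximum cut. The other is the counting bound on the covering radius of the cut space, or equivalently on the frustration of signed graphs; see Sol\'e and Zaslavsky \cite{SZ94}. We are not aware of an earlier use of this combination for rounding a network design LP.

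\section{Preliminaries}\label{sec:prelim}

We fix notation in Section~\ref{sec:notation} and state what we need from iterative rounding in Section~\ref{sec:jain}.

\subsection{Notation}\label{sec:notation}

We assume that the instance is feasible and scale the costs so that $c_e\ge1$ for all $e$. Let $T$ be the set of terminals and $t:=|T|\ge2$. A \emph{demand} is a pair $\{u,v\}$ with $r(u,v)\ge1$. We fix an optimal solution $\OPT$ and denote its cost by $\opt$. A \emph{tree component} of $\OPT$ is a connected component of $(V,\OPT)$ without a cycle.

For $S\subseteq V$, let $\delta(S)$ be the set of edges with exactly one end in $S$, and let $\delta_F(S):=\delta(S)\cap F$. Let $f(S)$ be the largest requirement of a pair separated by $S$, or $0$ if there is none. We write $a^+:=\max\{a,0\}$ and $c(x):=\sum_e c_ex_e$. The \emph{cut LP} is
\[
\lp:=\min\big\{c(x)\;:\;x(\delta(S))\ge f(S)\text{ for all }S\subseteq V,\ \ 0\le x\le1\big\}.
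\]
All linear programs below can be separated by minimum cut computations. Hence optimal vertices, and optimal dual solutions of polynomial support, can be computed in polynomial time \cite{GLS88}.

\subsection{Preliminaries on Iterative Rounding}\label{sec:jain}

Jain's algorithm returns a solution of cost at most $2\,\lp$ for any nonnegative costs. Running it with the costs of a set $F$ changed to zero gives the following.

\begin{lemma}[\cite{J01}]\label{lem:jain}
Given $F\subseteq E$, one can compute in polynomial time a solution whose cost is at most $c(F)+2\sum_{e\notin F}c_ex_e$ for every feasible solution $x$ of the cut LP.
\end{lemma}

In particular, if we know a feasible $x$, we can take $F=\{e:x_e\ge\frac12\}$ and obtain a solution of cost at most
\begin{equation}\label{eq:psi}
\Psi(x):=\sum_{e\in E}c_e\min\{1,2x_e\}\;=\;2c(x)-\sum_{e\in E}c_e(2x_e-1)^+ .
\end{equation}

We also use Jain's uncrossing lemma; see \cite[Section 4]{J01} or \cite[Section 4.1]{LRS11}.

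\begin{lemma}[\cite{J01}]\label{lem:uncrossing}
Let $z$ be positive weights on the edges of a multigraph with node set $T$, such that $z(\delta(S))\ge f(S)$ for all $S\subseteq T$. Then the incidence vectors of the cuts satisfied with equality are spanned by those of a laminar family of such cuts. In particular, their rank is at most $2t-3$.
\end{lemma}

\section{Overview of Our Approach}\label{sec:overview}

If $\opt$ is large compared to $n$, then \eqref{eq:psi} already suffices.

\begin{lemma}\label{lem:large}
For instances without Steiner nodes and with costs in $[1,M]$, one can compute a solution of cost at most $\lp+Mn$.
\end{lemma}

Otherwise it is enough to save $\Omega(n)$ compared to $2\,\opt$. Much as in \cite{GJT22}, we use two algorithms for two complementary cases. Our cases depend on the number of tree components of the unknown solution $\OPT$.

\begin{lemma}\label{lem:few}
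Consider an instance without Steiner nodes and with $\opt\le2Mn$, and let $\eta:=\frac1{3600M}$. If $\OPT$ has at most $\eta n$ tree components, one can compute a solution of cost at most $2\,\opt-\eta n$.
\end{lemma}

\begin{lemma}\label{lem:many}
Consider an instance without Steiner nodes, and let $\eta\in(0,1]$ be a constant such that $2/\eta$ is an integer. If $\OPT$ has more than $\eta n$ tree components, one can compute a solution of cost at most $2\,\opt-\frac{\eta^2}{112}\,n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thr:main}]
Run all three algorithms with $\eta=\frac1{3600M}$ and return the cheapest solution found. If $\opt\ge2Mn$, Lemma~\ref{lem:large} gives ratio $\frac32$. Otherwise Lemma~\ref{lem:few} or Lemma~\ref{lem:many} gives cost at most
\[
2\,\opt-\frac{\eta^2}{112}\,n\;\le\;\Big(2-\frac{\eta^2}{224M}\Big)\opt\;\le\;\Big(2-\frac1{3\cdot10^9M^3}\Big)\opt .\qedhere
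\]
\end{proof}

\subsection{Overview of the Algorithm for Few Tree Components}

In this case $\OPT$ has almost $n$ edges or more, and we add this inequality to the cut LP. A vertex of the resulting polytope has at most $2n$ fractional coordinates. So either its values exceed $\frac12$ by a substantial total amount, and \eqref{eq:psi} gives the saving, or there is a set $H$ of almost $2n$ edges with value close to $\frac12$.

Suppose for a moment that these values are exactly $\frac12$. Buying all of $H$ costs twice its LP contribution, so we want to discard a linear-size set $D\subseteq H$. This is safe if no cut loses more than half of its edges from $H$, whatever the requirements are.

We choose $D$ uniformly at random. While some requirement is violated, we take a violated cut and swap the kept and the discarded edges of $H$ in it. Each swap makes $D$ smaller, so the process ends. The danger is that $D$ shrinks to almost nothing. However, all sets visited differ from the initial one by a cut of $H$. There are at most $2^{n-1}$ cuts, against almost $2^{2n}$ initial sets. Most initial sets therefore have no small set within reach.

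With Steiner nodes the count of fractional edges is too weak. We then run the same argument on paths between terminals. An edge capacity that is tight adds one variable to the count, but it also adds a saving in \eqref{eq:psi}.

\subsection{Overview of the Algorithm for Many Tree Components}

Now $\OPT$ contains linearly many trees of constant size, each of which serves its own demands and nothing else. We would like to buy such trees directly, paying once rather than twice. We cannot tell which small trees belong to $\OPT$, and a wrong choice might not make the remaining problem any cheaper.

We may assume that $\opt$ is close to $\lp$, since otherwise Jain's algorithm is good enough. Then $\OPT$ nearly satisfies complementary slackness with an optimal dual solution $y$. It follows that most small trees of $\OPT$ are paid for by dual sets that separate only demands inside that tree. This property can be tested. Moreover, buying \emph{any} trees that have it makes bridges of $\OPT$ of comparable cost redundant, whether or not those trees belong to $\OPT$.

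\section{An Algorithm for Solutions with Few Tree Components}\label{sec:few}

In this section we prove Lemmas~\ref{lem:large} and~\ref{lem:few} and Theorems~\ref{thr:unit} and~\ref{thr:steiner}.

\subsection{Path Solutions}

Let $\Q$ be a set of simple paths in $G$, each joining two distinct terminals. We also view $\Q$ as a multigraph on $T$, with one edge per path. For $S\subseteq T$, let $\delta_\Q(S)$ be the set of paths with exactly one end in $S$.

\begin{definition}[path solution]
The \emph{load} of $z\in\mathbb R^\Q_{\ge0}$ on an edge $e$ is $\ell_z(e):=\sum_{P\ni e}z_P$. We call $z$ a \emph{path solution} if $\ell_z\le1$ and $z(\delta_\Q(S))\ge f(S)$ for all $S\subseteq T$. We denote by $\Pi(\Q,m)$ the polytope of path solutions with $z(\Q)\ge m$.
\end{definition}

The load of a path solution is feasible for the cut LP. We write
\[
c(z):=c(\ell_z)=\sum_{P\in\Q}c(P)z_P,\qquad g(z):=\sum_{e\in E}(2\ell_z(e)-1)^+ .
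\]
Since all costs are at least $1$, we have $\Psi(\ell_z)\le2c(z)-g(z)$. If there are no Steiner nodes, we always take $\Q=E$, and path solutions are just the feasible solutions of the cut LP. In general we use the following consequence of splitting-off, which is proved in Appendix~\ref{sec:splitting}.

\begin{lemma}\label{lem:splitting}
One can compute in polynomial time a set $\Q$ that admits a path solution of cost $\lp$.
\end{lemma}

\begin{lemma}\label{lem:support}
Let $z$ be a vertex of $\Pi(\Q,m)$ with $N$ positive coordinates, and let $N_1$ be the number of edges with load $1$. Then
\[
2z(\Q)-g(z)\;\le\;N\;\le\;2t-2+N_1\;\le\;2t-2+g(z)
\]
and
\[
\sum_{P:\,z_P>0}(1-2z_P)^+\;\le\;2t-2z(\Q)+2g(z).
\]
\end{lemma}

\begin{proof}
Restricted to the support of $z$, the tight constraints have rank $N$. The cut constraints contribute at most $2t-3$ by Lemma~\ref{lem:uncrossing}, the constraint $z(\Q)\ge m$ at most $1$, and the load constraints at most $N_1$. Each edge of load $1$ adds $1$ to $g(z)$. This proves the upper bounds on $N$.

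Paths with $z_P>\frac12$ are pairwise edge-disjoint, and each contains an edge of load at least $z_P$. Hence $\sum_P(2z_P-1)^+\le g(z)$. The remaining claims follow from the identity
\[
\sum_{P:\,z_P>0}(1-2z_P)^+\;=\;N-2z(\Q)+\sum_P(2z_P-1)^+ .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
Let $x$ be an optimal vertex of the cut LP. By Lemma~\ref{lem:support} it has fewer than $2n$ fractional coordinates. Each of them contributes at most $M/2$ to $\Psi(x)-c(x)$, and integral coordinates contribute nothing.
\end{proof}

\subsection{Rebalancing by Flipping Cuts}

Let $z$ be a path solution and $\beta>0$. Let $H\subseteq\Q$ be a set of pairwise edge-disjoint paths, all of whose edges have load at most $1-\beta$. For $D\subseteq H$ define
\[
z^D_P:=\begin{cases}(z_P-\beta)^+&\text{if }P\in D,\\ z_P+\beta&\text{if }P\in H\setminus D,\\ z_P&\text{otherwise.}\end{cases}
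\]
The loads of $z^D$ are at most $1$ for every $D$. We write $\delta_H(S):=\delta_\Q(S)\cap H$.

\begin{algorithm}[H]
\caption{Rebalancing}\label{alg:flip}
\begin{enumerate}\itemsep0pt
\item Choose $D\subseteq H$ uniformly at random.
\item While some $S\subseteq T$ has $z^D(\delta_\Q(S))<f(S)$, replace $D$ by $D\,\triangle\,\delta_H(S)$.
\item Return $D$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:flip}
Algorithm~\ref{alg:flip} runs in polynomial time and returns a set $D$ for which $z^D$ is a path solution. Moreover,
\[
\Pr\big[\,|D|\le|H|/14\,\big]\;\le\;2^{\,t-1-\frac58|H|}.
\]
\end{lemma}

\begin{proof}
A violated set $S$ can be found with one minimum cut computation per demand. For such a set,
\[
\beta\big(|\delta_H(S)\setminus D|-|\delta_H(S)\cap D|\big)\;\le\;z^D(\delta_\Q(S))-z(\delta_\Q(S))\;<\;0 .
\]
So more than half of $\delta_H(S)$ lies in $D$, and the flip decreases $|D|$. The loop thus ends after at most $|H|$ iterations, with a path solution.

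We have $\delta_H(S)\,\triangle\,\delta_H(S')=\delta_H(S\,\triangle\,S')$. Therefore the initial set $D_0$ and the final set $D$ satisfy $D_0=D\,\triangle\,\delta_H(S)$ for some $S\subseteq T$. There are at most $2^{t-1}$ distinct sets $\delta_H(S)$. The binary entropy of $\frac1{14}$ is less than $0.372<\frac38$, so $H$ has at most $2^{\frac38|H|}$ subsets of size at most $|H|/14$. Hence at most $2^{t-1+\frac38|H|}$ of the $2^{|H|}$ choices of $D_0$ can lead to $|D|\le|H|/14$.
\end{proof}

Whenever we apply the lemma, the failure probability is below $0.96$. We repeat the algorithm until $|D|>|H|/14$, which takes a constant number of rounds in expectation. This is the only use of randomness in the paper.

\subsection{Rounding Dense Path Solutions}

\begin{lemma}\label{lem:dense}
Let $K\ge1$ and $\eta:=\frac1{1800K}$. Given a vertex $z$ of $\Pi(\Q,m)$ with $z(\Q)\ge(1-\eta)t$ and $c(z)\le Kt$, one can compute a solution of cost at most $2c(z)-\eta t$.
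\end{lemma}

\begin{proof}
If $g(z)\ge\eta t$, then $\Psi(\ell_z)\le2c(z)-\eta t$ and we are done. Assume $g(z)<\eta t$. By Lemma~\ref{lem:support}, the support of $z$ contains at least $2t-3\eta t$ paths, and
\begin{equation}\label{eq:deficit}
\sum_{P:\,z_P>0}(1-2z_P)^+\;\le\;4\eta t .
\end{equation}
Let $H$ consist of the paths $P$ with $z_P\ge\frac13$ and $c(P)\le15K$ all of whose edges have load less than $\frac23$. We count the paths of the support that are left out.
\begin{itemize}\itemsep0pt
\item At most $12\eta t$ have $z_P<\frac13$, by \eqref{eq:deficit}.
\item At most $t/5$ have $z_P\ge\frac13$ and $c(P)>15K$, since each adds more than $5K$ to $c(z)$.
\item At most $9\eta t$ have $z_P\ge\frac13$ and contain an edge of load at least $\frac23$. Indeed, there are at most $3g(z)$ such edges, and each lies on at most three such paths.
\end{itemize}
Thus $|H|\ge\frac95t-24\eta t\ge\frac85t$. The paths in $H$ are edge-disjoint, because a shared edge would have load at least $\frac23$. We can therefore apply Lemma~\ref{lem:flip} with $\beta=\frac13$. It fails with probability at most $\frac12$, and we obtain a path solution $z^D$ with $|D|>|H|/14\ge\frac4{35}t$.

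We now bound $\min\{1,2\ell_{z^D}(e)\}$ for each edge $e$.
\begin{itemize}\itemsep0pt
\item If $e$ lies on a path of $D$, it is at most $2\ell_z(e)-\frac23$.
\item If $e$ lies on a path $P\in H\setminus D$, it is at most $1\le2\ell_z(e)+(1-2z_P)^+$, since $\ell_z(e)\ge z_P$.
\item Otherwise it is at most $2\ell_z(e)$.
\end{itemize}
Every path in $H$ has cost between $1$ and $15K$. With \eqref{eq:deficit} we get
\[
\Psi(\ell_{z^D})\;\le\;2c(z)-\tfrac23|D|+15K\cdot4\eta t\;\le\;2c(z)-\tfrac{8}{105}t+\tfrac1{30}t\;\le\;2c(z)-\eta t .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
A connected component with a cycle has at least as many edges as nodes, and a tree has one edge fewer than it has nodes. Hence $|\OPT|\ge(1-\eta)n$, and the incidence vector of $\OPT$ lies in $\Pi(E,(1-\eta)n)$. A cheapest vertex $z$ of this polytope has $c(z)\le\opt\le2Mn$. Apply Lemma~\ref{lem:dense} with $K=2M$.

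In the proof of Theorem~\ref{thr:main} we do not know whether the hypotheses hold. We simply skip this algorithm if the polytope is empty or $c(z)>2Mn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:steiner}]
Scale so that $c_{\min}=1$. Take $\Q$ from Lemma~\ref{lem:splitting} and let $z$ be a cheapest vertex of $\Pi(\Q,0)$. Then $c(z)=\lp$. Every terminal $v$ has $z(\delta_\Q(\{v\}))\ge r(v)\ge2$, so $z(\Q)\ge t$ and $\lp\ge t$. Lemma~\ref{lem:dense} with $K=\lp/t$ gives a solution of cost at most $2\,\lp-t^2/(1800\,\lp)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:unit}]
Let $z$ be a cheapest vertex of $\Pi(E,n-1)$, and write $X:=z(E)$ and $g:=g(z)$. Then $n-1\le X\le\opt$. If $g\ge0.04X$, then $\Psi(z)=2X-g\le1.96X$.

Assume $g<0.04X$. By Lemma~\ref{lem:support}, the size $N$ of the support satisfies $2X-g\le N\le2X+g$. Let $H:=\{e:0<z_e\le0.58\}$. At most $g/0.16$ edges have a larger value, so
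\[
|H|\;\ge\;2X-7.25g\;\ge\;1.71X\;\ge\;1.71(n-1).
\]
Apply Lemma~\ref{lem:flip} with $\beta=0.42$. It fails with probability at most $2^{-0.068(n-1)}<0.96$. Each edge of $D$ has $z^D_e\le0.16$ and contributes at most $0.32$ to $\Psi(z^D)$. Every other edge of the support contributes at most $1$. Therefore
\[
\Psi(z^D)\;\le\;N-0.68\,|D|\;\le\;2.04X-0.68\cdot\tfrac{1.71}{14}X\;<\;1.96X .\qedhere
\]
\end{proof}

\section{An Algorithm for Solutions with Many Tree Components}\label{sec:many}

In this section we prove Lemma~\ref{lem:many}. There are no Steiner nodes, so every connected component of $(V,\OPT)$ has at least two nodes. Let $s:=2/\eta$.

\subsection{The Algorithm}

Let $x$ be an optimal solution of the cut LP and $E_1:=\{e:x_e=1\}$. Let $(y,w)$ be an optimal solution, of polynomial support, to the dual
\[
\max\Big\{\sum_Sf(S)y_S-\sum_ew_e\;:\;y(e)\le c_e+w_e\text{ for all }e\in E,\ \ y,w\ge0\Big\},
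\]
where $y(e):=\sum_{S:\,e\in\delta(S)}y_S$. By complementary slackness, $w_e=0$ for $e\notin E_1$.

\begin{definition}[closed and good sets]
A set $K\subseteq V$ with $|K|\ge2$ is \emph{closed} if $G[K]$ is connected and every demand with an end in $K$ has both ends in $K$ and requirement $1$.

For a closed set $K$, let $\S(K)$ be the family of sets $S$ such that $f(S)=1$, $\delta(S)\cap E_1=\emptyset$, and all demands separated by $S$ lie in $K$. Let $\cov(K):=\sum_{S\in\S(K)}y_S$, and let $\mst(K)$ be the cost of a minimum spanning tree of $G[K]$.

A closed set $K$ is \emph{good} if $|K|\le s$ and $\cov(K)\ge\frac34\mst(K)$.
\end{definition}

Every $S\in\S(K)$ separates at least one demand. Hence disjoint closed sets have disjoint families $\S(K)$.

\begin{algorithm}[H]
\caption{Algorithm for many tree components}\label{alg:many}
\begin{enumerate}\itemsep0pt
\item Compute $x$ and $(y,w)$, and enumerate all good sets.
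\item Choose an inclusionwise maximal family $K_1,\dots,K_q$ of pairwise disjoint good sets.
\item Let $F$ be the union of minimum spanning trees of $G[K_1],\dots,G[K_q]$, and complete $F$ using Lemma~\ref{lem:jain}.
\item Return this solution or the solution of cost at most $\Psi(x)$, whichever is cheaper.
\end{enumerate}
\end{algorithm}

The enumeration considers $n^{O(s)}$ sets, and the other steps take polynomial time.

\subsection{Approximate Complementary Slackness}

We compare with the feasible solution $O:=\OPT\cup E_1$. Define
\[
\Delta:=c(O)-\lp,\qquad\slk(S):=|\delta_O(S)|-f(S),\qquad\rho_e:=c_e+w_e-y(e).
\]
The numbers $\slk(S)$ are nonnegative integers, and $\rho_e\ge0$. Since $w$ is supported on $E_1\subseteq O$, strong duality gives
\begin{equation}\label{eq:slack}
\Delta\;=\;\sum_Sy_S\,\slk(S)+\sum_{e\in O}\rho_e .
\end{equation}

Call a tree component of $\OPT$ \emph{clean} if none of its nodes is incident to an edge of $E_1$. A clean component is also a connected component of $(V,O)$. Its node set $K$ is closed, because $\OPT$ is feasible and a tree provides only one path between two nodes. We identify the component with $K$ and write $O[K]$ for its edge set.

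\begin{lemma}\label{lem:clean}
At most $8\Delta$ clean components $K$ satisfy $\cov(K)<\frac34c(O[K])$.
\end{lemma}

\begin{proof}
Let $A$ be the set of edges of all clean components. We claim that every $S$ with $\delta_A(S)\ne\emptyset$ satisfies one of the following.
\begin{enumerate}[label=(\alph*)]\itemsep0pt
\item $|\delta_A(S)|\le2\,\slk(S)$.
\item $\delta_O(S)$ is a single edge of a clean component $K$, and $S\in\S(K)$.
\end{enumerate}
If $f(S)\ge2$, a demand attaining $f(S)$ lies outside the clean components. Its paths cross $S$ in at least $f(S)$ edges of $O\setminus A$, so $|\delta_A(S)|\le\slk(S)$ and (a) holds.

If $f(S)\le1$ and $\slk(S)\ge1$, then $|\delta_A(S)|\le\slk(S)+1\le2\,\slk(S)$, so again (a) holds.

In the remaining case $f(S)\le1$ and $\slk(S)=0$. Then $f(S)=1$ and $\delta_O(S)=\{e\}$ for an edge $e$ of some clean component $K$. Every demand separated by $S$ is joined by a path in $O$. This path must use $e$, so the demand lies in $K$. No edge of $E_1$ crosses $S$, since $E_1\subseteq O$ and $e\notin E_1$. This proves (b).

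For $e\in A$ we have $w_e=0$, and hence $c_e=y(e)+\rho_e$. Summing over the edges of a clean component $K$ yields
\[
c(O[K])\;\le\;\cov(K)+\sum_{S\text{ satisfying (a)}}y_S\,|\delta_{O[K]}(S)|+\sum_{e\in O[K]}\rho_e .
\]
By (a) and \eqref{eq:slack}, it follows that
\[
\sum_{K\text{ clean}}\big(c(O[K])-\cov(K)\big)^+\;\le\;2\Delta .
\]
A component as in the statement contributes more than $\frac14c(O[K])\ge\frac14$ to this sum.
\end{proof}

\subsection{Removing Redundant Bridges}

The next lemma holds for any disjoint good sets. They need not be components of $\OPT$.

\begin{lemma}\label{lem:exchange}
The solution computed in step~3 of Algorithm~\ref{alg:many} has cost at most $2c(O)+2\Delta-q/2$.
\end{lemma}

\begin{proof}
Let $\S$ be the disjoint union of $\S(K_1),\dots,\S(K_q)$. If $S\in\S$ and $\slk(S)=0$, then $\delta_O(S)$ consists of a single edge $e_S$, and $e_S\notin E_1$. Let $B$ be the set of all these edges.

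We first show that $(O\setminus B)\cup F$ is feasible. A demand inside some $K_i$ has requirement $1$ and is served by $F$. Any other demand $\{u,v\}$ is separated by no set in $\S$. A simple $u$-$v$ path in $O$ therefore crosses each such set an even number of times. If $\delta_O(S)=\{e_S\}$, this number must be zero. So all simple $u$-$v$ paths in $O$ avoid $B$.

Next we bound $c(B)$ from below. Edges of $B$ have $w_e=0$, so $c_e\ge y(e)$. By \eqref{eq:slack}, the sets with $\slk(S)\ge1$ have total dual value at most $\Delta$. Hence
\[
c(B)\;\ge\;\sum_{S\in\S:\ \slk(S)=0}y_S\;\ge\;\sum_{i=1}^q\cov(K_i)-\Delta .
\]
Apply Lemma~\ref{lem:jain} with the incidence vector of $(O\setminus B)\cup F$. The solution of step~3 costs at most
\[
c(F)+2\big(c(O)-c(B)\big)\;\le\;2c(O)+2\Delta-\sum_{i=1}^q\big(2\cov(K_i)-\mst(K_i)\big).
\]
Since $K_i$ is good, each term of the sum is at least $\frac12\mst(K_i)\ge\frac12$.
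\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Let $\gamma:=\eta^2/112$. By \eqref{eq:psi} we have $\Psi(x)\le2\,\lp-c(E_1)$. So we are done if $\opt-\lp\ge\gamma n$ or $c(E_1)\ge\gamma n$. Assume that neither holds. Then
\[
|E_1|<\gamma n,\qquad c(O)<\opt+\gamma n,\qquad\Delta<2\gamma n .
\]

Among the more than $\eta n$ tree components of $\OPT$, at most $2\gamma n$ are not clean. At most $\eta n/2$ have more than $s$ nodes. At most $16\gamma n$ are as in Lemma~\ref{lem:clean}. The node sets of all the others are good, because $\mst(K)\le c(O[K])$. Their number is at least $\eta n/2-18\gamma n\ge\eta n/4$.

By maximality, each of these disjoint good sets meets some $K_i$. Each $K_i$ meets at most $s$ of them. Therefore $q\ge\eta n/(4s)=\eta^2n/8=14\gamma n$. By Lemma~\ref{lem:exchange}, the algorithm returns a solution of cost at most
\[
2\,\opt+2\gamma n+4\gamma n-7\gamma n\;=\;2\,\opt-\gamma n .\qedhere
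\]
\end{proof}

\appendix

\section{From Edges to Paths: Proof of Lemma~\ref{lem:splitting}}\label{sec:splitting}

The argument follows the use of splitting-off by Goemans and Bertsimas \cite{GB93}. \emph{Splitting off} two edges $\{a,v\}$ and $\{v,b\}$ replaces them by an edge $\{a,b\}$, which is discarded if it is a loop. We use the following theorem of Lov\'asz \cite{L76}. In a multigraph in which all degrees are even, the edges at any node $v$ can be split off in pairs until $v$ is isolated, without changing the edge-connectivity between any two other nodes.

\begin{proof}[Proof of Lemma~\ref{lem:splitting}]
We first show that a path solution of cost at most $\lp$ exists. Let $x$ be a rational optimal solution of the cut LP, with common denominator $d$. Take $2d\,x_e$ copies of each edge $e$. All degrees are even, and any two nodes $u,v$ are joined by $2d\,r(u,v)$ edge-disjoint paths.

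Isolate the Steiner nodes one after the other by Lov\'asz's theorem. The degrees stay even throughout. Each remaining edge stands for a walk between two distinct terminals, and these walks use every copy of an edge at most once. Replace each walk by a simple path inside it with the same ends, and give that path weight $\frac1{2d}$. The result is a path solution with load at most $x$.

To compute such a solution, we use a linear program with one $u$-$v$ flow in the bidirected graph for each pair of terminals $\{u,v\}$. The value of this flow is a variable $\varphi_{uv}\ge0$. The total flow on each edge, summed over both directions and all pairs, is at most $1$. For every $S\subseteq T$ we require
\[
\sum_{u\in S,\ v\in T\setminus S}\varphi_{uv}\;\ge\;f(S).
\]
The objective is the total cost of the flows. This program has polynomially many variables and can be separated by minimum cut computations. By the first part its value is at most $\lp$.

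Decompose each flow of an optimal solution into at most $2|E|$ simple paths and cycles, and drop the cycles. This gives the set $\Q$ and a path solution of cost at most $\lp$. Its cost is exactly $\lp$, because its load is feasible for the cut LP.
\end{proof}

\end{document}
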